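\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\diam}{diam}

\title{Fast Holes and the Time-Optimal $k$-Server Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the time-optimal $k$-server problem, $k$ servers stand in a metric space and points of the space are requested one at a time. After each request the servers move simultaneously so that one of them reaches the requested point, and the cost is the longest distance that any of them travels. How much does an algorithm lose by not knowing the future requests?

The best deterministic competitive ratio was known to lie between $2k-1$ and $k^2$, and no subquadratic upper bound was known even on the line. We show that the ratio is $k^{1+o(1)}$, by giving an algorithm that achieves this in every metric space. It is built on the `fast holes' that Gillott used in the Covering pursuit game.
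\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The $k$-server problem of Manasse, McGeoch and Sleator \cite{MMS} takes place in a metric space, where $k$ servers start in a configuration $X_0$. Requests $r_1,r_2,\dots$ arrive at points of the space. After each one, and before seeing the next, we must move the servers so that one of them stands on the request. Any number of servers may move, and several may share a point. Write $\OPT$ for the least cost of serving the sequence when it is known in advance. An online algorithm is \emph{$c$-competitive} if its cost is always at most $c\cdot\OPT+\alpha$, where $\alpha$ does not depend on the requests.

Classically, the cost is the total distance travelled. This paper is about the \emph{time model}, in which the servers move in parallel and a step costs the largest distance travelled by one server. Both the algorithm and $\OPT$ are charged in this way. The model goes back to Fiat, Rabani and Ravid \cite{FRR}, who called it the min-time server problem.

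The smallest interesting example is a path with $k+1$ vertices. Here just one vertex is empty. We can make any other vertex the empty one at cost $1$, however far away it is, by sliding all the servers in between by one place. Always emptying the least recently requested vertex is then $k$-competitive. No algorithm does better, since an adversary can always request our empty vertex, while $\OPT$ need only slide once every $k$ requests (see \cite{FKSW}).

In general much less was known. Koutsoupias and Taylor \cite{KT} noted that a $c$-competitive algorithm for the classical problem is $ck$-competitive in the time model. With the theorem of Koutsoupias and Papadimitriou \cite{KP} this gives $2k^2-k$, and with the recent proof of the $k$-server conjecture by Coester, Koutsoupias and Zbysi\'nski \cite{CKZ} it gives $k^2$. On trees, Koutsoupias and Taylor obtained $k(k+1)/2$. From below, Frei, Komm, Stocker and Whittington \cite{FKSW} found a space that forces the ratio $2k-1$, and they posed the problem of closing the gap between the linear and the quadratic bounds. The gap has remained even on the line; see Schwede \cite{Sch}, who solves a variant there with exactly $k$ cumulative requests. If randomness is allowed and the requests are fixed in advance, the $O(\log^2k)$ bound announced in \cite{OAI} for the classical problem gives $O(k\log^2k)$. For deterministic algorithms this route cannot beat $k^2$, as the classical ratio is at least $k$.

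Our main result is that the linear bound has the right exponent. In Theorem 4.2 we give, for every metric space, a deterministic algorithm with competitive ratio
\[
k\cdot\exp\Big(O\big((\ln k)^{2/3}(\ln\ln k)^{1/3}\big)\Big)=k^{1+o(1)}.
\]
The bound does not depend on the number of points or on the range of distances. We do not determine whether the factor $k^{o(1)}$ can be replaced by a constant.

The idea comes from a pursuit game. Gillott \cite{Gil} showed that $O(n^{1.999})$ cops can keep a fast robber covered on the $n$ by $n$ grid. His cops form teams, each playing recursively against a phantom robber in its own sub-square. There is one team too few, and the vacancy is sent across the grid by sliding a whole line of teams at once. We too use recursive teams, and we move servers between them by sliding. The differences are that our regions must be built from the requests as they arrive, and that we do not know how many servers a region should get. We settle the second point by comparison with phantom offline servers.

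Section 1 contains the two tools: a bound for moving many holes at once, and a rule by which a team decides how many servers to hold. In Section 2 we describe the strategy and check that it never runs out of servers. In Section 3 we show that an average phantom is relevant at only a few scales, which is what frees the result from the range of distances. We add up the cost in Section 4, and Section 5 has some questions.

Several ingredients have relatives in earlier work. Sharing servers recursively among clusters is the approach of \cite{CMP,BBMN}. Clusters that are built online, and that merge, appear in \cite{BCLLM,Lee}. Letting a region gain servers at a rate proportional to the number it already has is used in \cite{BEJK}, and counting the scales at which a ball doubles is familiar from \cite{FRT}. We do not need any result from these papers.

\section{Holes, phantoms and clocks}

We begin with the fast hole. For a configuration $X$ and points $p,p'$, let $g_X(p,p')$ be the least $g$ such that one can get from $p$ to $p'$ in steps of length at most $g$, stopping on the way only at points occupied in $X$. Sliding along such a route takes a server from $p$ to $p'$ at cost $g_X(p,p')$, which may be far less than $d(p,p')$.

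We shall need to do this many times in one step. The danger is that one slide removes a stepping stone that another needs. The next lemma says that we may nevertheless measure every slide in the original configuration. We regard a configuration as a formal sum of points $[p]$.

\begin{lemma}\label{holes}
Let $X$ and $X'$ be configurations with $X'-X=\sum_i([p_i']-[p_i])$. Then we can move from $X$ to $X'$ in one step of cost at most $\sum_i g_X(p_i,p_i')$.
\end{lemma}

\begin{proof}
The function $g_X$ satisfies the triangle inequality, as we may join two routes and omit their common end. So by combining pairs we may assume that no $p_i$ equals any $p_j'$. Then the $p_i$ are the positions of distinct servers of $X$, and $X'$ consists of the other servers of $X$ together with new servers at the $p_i'$. Put $g_i=g_X(p_i,p_i')$.

We verify Hall's condition. Let $A$ be a non-empty set of servers of $X'$, made up of a set $A_0$ of old servers and, after relabelling, the new servers at $p_1',\dots,p_a'$, where $g_1\le\dots\le g_a$. Let $\rho_i=g_1+\dots+g_i$. We claim, for $0\le i\le a$, that at least $i$ servers of $X$ outside $A_0$ lie within distance $\rho_i$ of $A$.

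Suppose this holds for $i-1$. If $p_1,\dots,p_i$ all lie within $\rho_{i-1}$ of $A$ then we are done. Otherwise some $p_j$ with $j\le i$ is further away. The route from $p_j'$ to $p_j$ has steps of length at most $g_i$, so it contains an occupied point whose distance from $A$ lies in $(\rho_{i-1},\rho_i]$. This gives one more server, and proves the claim. Taking $i=a$, at least $|A|$ servers of $X$ lie within $\sum_i g_i$ of $A$, as required.
\end{proof}

Next come the phantoms. A \emph{$q$-timetable} for requests $r_1,\dots,r_m$ consists of times $\tau_1\le\dots\le\tau_m$ and an assignment of each request to one of at most $q$ \emph{phantoms}, such that $d(r_i,r_j)\le|\tau_i-\tau_j|$ whenever $r_i$ and $r_j$ have the same phantom. Its \emph{length} is $\tau_m-\tau_1$. The \emph{position} of a phantom is the last request assigned to it. A timetable restricts to any subsequence, and an offline solution gives a $k$-timetable whose length is at most its cost.

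Suppose the requests carry stamps $t_1\le\dots\le t_m$. A timetable is \emph{calm at $t$} if $\tau_m-\tau_i\le t-t_i$ for all $i$. In words, the time it has spent since any request is at most the age of that request. The sequence is \emph{$q$-calm at $t$} if it has such a $q$-timetable. The basic example is
\begin{equation}\label{rootclock}
t_i=\text{the least length of a $k$-timetable for }r_1,\dots,r_i.
\end{equation}
These stamps can be computed online and are at most $\OPT$. With them, $r_1,\dots,r_m$ is $k$-calm at $t_m$, because a shortest timetable spends at least $t_i$ on the first $i$ requests.

Now consider a team that looks after some of the requests. It could hold exactly as many servers as a calm timetable needs, but this number may oscillate very quickly. Instead we let the team run a clock of its own, which gets ahead when the team is short of servers. The further ahead it is, the more servers it may hold.

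Fix $T>0$ and put $\theta_q=T\sum_{i=1}^{q-1}1/i$, so that $\theta_1=0$. The team sees an \emph{outer clock} $t$, which increases continuously and stands still while the team handles a request. It keeps its own clock $s$, and its \emph{lead} is $s-t$. It is born with $s=t$ and with one request, stamped $s$. Call a value $s$ \emph{admissible} if, for some $q$ with $\theta_q\le s-t$, the team's requests with the team's own stamps are $q$-calm at $s$. The admissible values form a closed half-line whose end depends continuously on $t$. The rule is as follows.
\begin{itemize}
\item When $t$ increases, $s$ increases by as little as is needed to stay admissible.
\item When a request arrives, $s$ increases continuously, if need be, until it is admissible with the new request included and stamped $s$. The team then stamps the request.
\item The team's \emph{quota} is the number $q$ such that $\theta_q$ is the last threshold that the lead has equalled.
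\end{itemize}
So when the quota is $q$, the lead is less than $\theta_{q+1}$, and it is more than $\theta_{q-1}$ if $q\ge2$. Each request also has an \emph{outer stamp}, the value of $t$ when it arrived.

\begin{lemma}\label{lead}
The following hold at every moment, where $q$ denotes the quota.
\begin{enumerate}
\item[(a)] The requests that the team has stamped are $q$-calm at $s$.
\item[(b)] If the requests received, with their outer stamps, are $n$-calm at $t$, then $q\le n$.
\item[(c)] If the requests received have an $\ell$-timetable of length at most $2T$, then the lead is at most $\theta_\ell+2T$ and $q\le8\ell$.
\item[(d)] Over the life of the team so far, $\int q\,ds-\int q\,dt$ is at most $T$ times the present quota.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $s$ is admissible for the stamped requests and the lead is less than $\theta_{q+1}$.

For (b) and (c), suppose that the requests received, with outer stamps $t_1,\dots,t_m$, are $n$-calm at some $t^*\ge t$. We show that $s\le t^*+\theta_n$. Take a calm $n$-timetable and shift it so that $\tau_m=t^*$. Then $\tau_i\ge t_i$ for all $i$. At any past moment put $z=\max(\tau_i,t)+\theta_n$, where $r_i$ is the latest request and $t$ is the outer clock at that moment. This quantity never decreases, and it equals $\tau_i+\theta_n$ while $r_i$ is being handled.

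We claim that $s\le z$ throughout. By induction, each stamp $s_j$ that the team has already given is at most $\tau_j+\theta_n$. So $z-s_j\ge\tau_i-\tau_j$, and also $z-t\ge\theta_n$. Hence $z$ is admissible, and $s$ never has to pass it. At the present moment $z=t^*+\theta_n$, as we wanted.

Taking $t^*=t$ gives (b). In (c) we may take $t^*=t+2T$, and $\theta_{8\ell}-\theta_\ell\ge T\ln8>2T$.

For (d), the difference is the integral of $q$ with respect to the lead. A stretch of constant quota contributes $T$ if it ends with a rise in the quota, and at most $-T$ if it ends with a fall. The last, unfinished, stretch contributes at most $T$. As the quota starts at $1$, the result follows.
\end{proof}

It is important that (b) has no constant factor in it. We have no more servers than $\OPT$ does, and (b) is what will make the quotas add up.

\section{The strategy}

The plan is to divide the recent requests, at every scale, into clusters which are too far apart to share a phantom. Each cluster is given a team. We also leave servers posted along the older requests, so that a hole can always cross a cluster cheaply, however long and thin the cluster is.

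Two refinements are needed. There may be a great many scales at which almost all the servers are in one cluster, and we cannot afford to pay for them at each of these. So one cluster, the leader, gets no team of its own and is passed directly to the next scale. Also, if every team used its own clock to decide when to rebuild its clusters, the losses from the leads would multiply over many nested teams. So teams of comparable size will share a calendar.

Let $k$ be large, and put
\[
B=\big\lceil\exp\big((\ln k)^{2/3}(\ln\ln k)^{1/3}\big)\big\rceil,\qquad M=B^3,\qquad b=B^5,
\]
\[
L=\lceil\log_2k\rceil+1,\qquad h=\lceil\log_bk\rceil+3,\qquad E=8hL^{h+2}.
\]
Then $\ln E=O((\ln k)^{1/3}(\ln\ln k)^{2/3})$, so $E=B^{o(1)}$. Until Theorem 4.2 we assume that we know a bound $\Delta>0$ on the diameter of the requests and starting positions. For $j\in\mathbb Z$ let
\[
D_j=\Delta b^{-j},\qquad T_j=D_j/(10M).
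\]

\textbf{The tree.} We maintain a tree of \emph{teams} and \emph{phases}. Each has a level, and a \emph{record}, which is the sequence of requests that have been handed to it. The root is a team of level $0$. A team or phase of level $j$ has at most one \emph{sub-phase} at a time, of level $j+1$. A phase of level $j$ may also have \emph{sub-teams}, of level $j$. When an object dies, so does everything below it. The \emph{trunk} of a team consists of the team, its sub-phase, the sub-phase of that, and so on. The team is the \emph{owner} of these phases.

The root has quota $k$, and its clock is given by \eqref{rootclock}, so it satisfies Lemma \ref{lead}(a). Any other team, of level $j$ say, follows the rule of Section 1 with $T=T_j$. Its outer clock is the clock of the owner of its parent phase.

\textbf{Clusters.} In the record of a phase of level $j$, join two requests if they are within distance $D_j$. The components are the \emph{clusters}. The \emph{demand} of a cluster, or of any subsequence of the record, is the least $\ell$ for which it has an $\ell$-timetable of length at most $2T_j$. One cluster is the \emph{leader}; initially it is the cluster of the first request. Each other cluster has at most one sub-team. When the phase receives a further request $r$, it does the following.
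\begin{enumerate}
\item The old clusters within distance $D_j$ of $r$, if any, merge with $r$ to form a cluster $K$. If the leader is among them, then $K$ is the leader and all their teams die. Otherwise we choose one of them of largest demand, $K$ inherits its team if it has one, and the teams of the others die.
\item If the demand of $K$ is more than twice that of the leader, there is a \emph{takeover}. That is, $K$ becomes the leader, and both the team of $K$ and the sub-phase die.
\item If $K$ is the leader, $r$ is handed to the sub-phase. Otherwise it is handed to the team of $K$, a new team being born if there is none.
\end{enumerate}
Thus no cluster has more than twice the demand of the leader. The record of the sub-phase lies in the leader, and the record of a sub-team lies in its cluster.

\textbf{Leagues.} The life of a team other than the root is cut into \emph{epochs}. An epoch that starts with quota $q_0$ ends when the quota reaches $2q_0$ or $q_0/2$, or when the team dies. When an epoch ends, the team's sub-phase dies. The root has a single epoch.

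Epochs are grouped into \emph{leagues}, and each league has a \emph{head} and a \emph{size}. The epoch of the root is the head of a league of size $k$. A phase belongs to the league of the current epoch of its owner. Suppose that a phase is in a league of size $n$, and that one of its sub-teams starts an epoch with quota $q_0$. If $2q_0\le n/B$, the epoch is \emph{small}, and it is the head of a new league of size $2q_0$, a \emph{child} of the old one. Otherwise the epoch is \emph{large}, and it joins the old league. We speak of the clock, record and quota of an epoch, meaning those of its team. Note that the quota of a head is at most the size of its league.

Each league has a \emph{calendar} $u$, which starts at $0$ and increases in four ways.
\begin{enumerate}
\item[(C1)] It gains every increase in the clock of the head.
\item[(C2)] It gains $1/M$ times every increase in the clock of each of its large epochs.
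\item[(C3)] It jumps by $T_{j+1}$ when one of its large epochs begins or ends, where $j$ is the level of the team.
\item[(C4)] It jumps by $T_{j+h}$ at a takeover in one of its phases of level $j$.
\end{enumerate}
The \emph{slots} of level $j$ are the intervals $[aT_j,(a+1)T_j)$ with $a\in\mathbb Z$. A phase of level $j$ is given the slot of level $j$ that contains the calendar at its birth, and it dies as soon as the calendar leaves that slot.

\textbf{A round.} When a request $r$ arrives, the root advances its clock continuously to the new value of \eqref{rootclock}, with the other clocks responding, and then $r$ is handed down the tree. A team that receives $r$ stamps it and then hands it to its sub-phase. Deaths take effect at once. If the object holding $r$ dies, then $r$ returns to the lowest surviving object on its route. This object has just lost its sub-phase, and $r$ is again due to go to its sub-phase. Whenever $r$ is due to go to a sub-phase that does not exist, we extend the trunk by new phases of all the remaining levels, each with record $r$, and the round ends.

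The infinitely many levels do no harm. Once $D_{j-1}$ is smaller than every non-zero distance between the requests so far, the record of a phase of level $j$ consists of copies of one point. Such a phase has no sub-teams or takeovers, and simply passes requests on. If $r$ reaches these levels, the round ends too.

\textbf{The servers.} Each team has a \emph{base}. At first this is its first request, and it moves to $r$ whenever new phases are added to its trunk. At the end of each round, the base is in the team's record and in the leader of every phase on its trunk. Indeed, this is so just after a move, and a takeover in a surviving phase is followed by a move in the same round.

In each phase or team of level $j\ge1$, a request becomes an \emph{anchor} if it is more than $D_j$ from all earlier anchors of that object. At level $j$, `near' will mean within distance $2MT_j=D_j/5$. At the end of a round, an anchor of an object is a \emph{post} if it is near neither the base of the trunk containing that object, nor any request in the record of a live sub-phase or sub-team of that object.

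The servers move once, at the end of the round. The root receives all $k$ of them. A team gives each sub-team of each phase on its trunk that sub-team's quota, puts one server on each post of its trunk, and puts the rest on its base.

This completes the description. We first record some simple bounds. For a team $P$ other than the root, write $\ell_P$ for the demand of its final record, and $T_P$ for $T_j$, where $j$ is its level. We define $T_v$ for a phase $v$ in the same way.

\begin{lemma}\label{basic}
In a league of size $n$, every cluster has demand at most $n$, and every phase has at most $L-1$ takeovers. A team $P$ other than the root always has quota at most $8\ell_P$. In its whole life its clock advances by at most $2MT_P$, and it has at most $6M$ epochs and at most $24M\ell_P$ changes of quota.
\end{lemma}

\begin{proof}
During a phase of level $j$, the clock of the head advances by at most $T_j$, by (C1). So a calm timetable for the head restricts to an $n$-timetable of length at most $T_j$ for the record of the phase. This bounds the demands, and each takeover doubles the demand of the leader.

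By (C1) and (C2), the outer clock of $P$ advances by at most $MT_P$ while $P$ lives. By Lemma \ref{lead}(c), its quota is at most $8\ell_P$ and its lead is between $0$ and $(L+2)T_P\le MT_P$. So its clock advances by at most $2MT_P$. The lead falls only as fast as the outer clock rises, so its total variation is at most $3MT_P$. Doubling or halving the quota changes the lead by at least $T_P\ln2$, and each change of quota takes a change in the lead of at least $T_P/(8\ell_P)$.
\end{proof}

A round creates at most one team, so in particular there are only finitely many changes of quota and jumps of calendars in a round. We can now check that the strategy is legal, and that the holes have stepping stones.

\begin{lemma}\label{legal}
At the end of each round, every team has at least one server left for its base, and the latest request is a base. Moreover, every request in the record of a live phase of level $j$ is within $3D_j$ of a server.
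\end{lemma}

\begin{proof}
Take a team with quota $q$ and a calm $q$-timetable for its record. To each sub-team of a phase on its trunk, associate the phantoms that serve the sub-team's record. By Lemma \ref{lead}(b), there are at least as many of these as the sub-team's quota. To each post on the trunk, and to the base, associate the phantom that serves it. It is enough to show that no phantom is used twice.

Let $Z$ be a member of the trunk, of level $j\ge1$. The team's clock has advanced by at most $2MT_j$ since any request in the record of $Z$ was stamped. So two requests in this record have different phantoms unless they are near each other. Now a post of $Z$ is not near any other post of $Z$, nor the base, nor any request of a sub-team of $Z$, nor any request of the sub-phase of $Z$. The last of these covers everything further down the trunk. Also, different sub-teams of $Z$ lie in different clusters, while the base and everything further down the trunk lie in the leader. So no phantom is used twice.

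The latest request ends the round in phases of arbitrarily large level on some trunk. Their records contain only one point, which is therefore the base.

Finally, a request in the record of an object of level $j$ is within $D_j$ of an anchor. This anchor is a post, or is near a base, or is near a request in the record of an object immediately below. Continuing downwards we reach a server, and we meet at most two objects of each level. The total distance is at most $2\cdot\frac65\sum_{i\ge j}D_i\le3D_j$.
\end{proof}

The part of this argument that concerns sub-teams applies also during a round, whenever the team's clock is advancing. So at such moments
\begin{equation}\label{quotas}
\text{the quotas of the sub-teams along a trunk add up to at most the team's quota.}
\end{equation}

We now turn to the cost of a round. The first round costs at most $\Delta$. In a later round, imagine that the base which is due to move stays put until the very end. Everything else is then a sum of \emph{transfers} $[p']-[p]$ of single servers. Creating or removing a post is a transfer between the post and the base. Each unit of quota that a team gains or loses, including at birth and death, is a transfer between its base and the base of the owner of its parent phase. The level of a transfer is the level of the post or team concerned.

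\begin{lemma}\label{price}
The cost of a round after the first is at most the sum of the following charges. Each transfer of level $j$ is charged $9D_{j-1}$. A move of a base from $c$ to $r$, made in an epoch whose league has size $n$ and whose head has level $i$, is charged $\min(d(c,r),\,9nD_i)$.
\end{lemma}

\begin{proof}
Let $X$ be the configuration before the round. Suppose that, at some moment of the round, $p$ and $p'$ are different points in one cluster of a phase of level $i$ that was alive before the round. By Lemma \ref{legal}, the old requests of this cluster are within $3D_i$ of $X$, and the new one, if present, is within $4D_i$. So $g_X(p,p')\le9D_i$. For $i=0$ this inequality holds for any two requests, as $D_0=\Delta$.

Both ends of a transfer of level $j$ lie in the record of a phase of level $j$ that was alive before the round. If $j\ge2$, this record lies in one cluster of level $j-1$. So Lemma \ref{holes} performs all the transfers within their charges. The servers on the moving base can then go to $r$ together at cost $d(c,r)$, and the two steps may be made as one. Alternatively, there are at most $n$ of these servers, and $c$ and $r$ both lie in the record of the head. So we may instead include them in Lemma \ref{holes}, at cost $9D_i$ each.
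\end{proof}

This is where the fast holes matter. A cluster of level $j-1$ can have diameter of order $kD_{j-1}$, so sending one server across it directly could cost an extra factor of $k$. That is exactly the factor we are trying to save.

\section{Counting phantoms}

Fix a finite sequence of requests and one league. In this section all phases and calendar times refer to this league. Let $n$ be its size, and let $j_0$ be its \emph{top level}, one more than the level of its head. Put $T=T_{j_0}$. Let $t$ be the total advance of the head's clock during its epoch, and $U$ the final value of the calendar. The \emph{budget} of the league is
\[
W=n(t+T).
\]
Our aim is to show that the children of the league have total budget not much more than $W$.

We start with two lemmas saying that not too many things happen at once. The \emph{depth} of a team below the head is the number of teams above it, up to and including the head.

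\begin{lemma}\label{few}
Every large epoch of the league has depth less than $64B$. At any moment, at most $2^{12}B^2$ epochs of the league are in progress.
\end{lemma}

\begin{proof}
Take a calm $n$-timetable for the head. In a live phase of the league, different clusters use disjoint sets of phantoms, and each uses at least as many as its demand. A team in a large epoch has quota more than $n/(4B)$. So its cluster has demand more than $n/(32B)$, and the leader of its parent phase has demand more than $n/(64B)$.

For nested teams, these leaders use disjoint sets of phantoms, which bounds the depth. For two teams of equal depth, the routes to them from the head separate at some phase, so their clusters use disjoint sets of phantoms. Hence there are fewer than $32B$ of each depth.
\end{proof}

\begin{lemma}\label{mult}
Let $I$ be a slot of level $j$.
\begin{enumerate}
\item[(a)] Let $V$ be a set of phases with slot $I$. If we can choose a request from the record of each, so that the chosen requests are pairwise within $D_j$, then $|V|\le L^h$.
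\item[(b)] At most $2^{12}B^2L^h$ phases have slot $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we count the ancestors of the members of $V$ level by level. There is only one at the top level. Let $v$ be an ancestor phase of level $i<j$. Take two members of $V$ below $v$, and the moments at which their chosen requests entered them. Between these moments the calendar stays in $I$, so it makes no jump of $T_j$ or more. In particular, by (C3), no large epoch of a sub-team of $v$ begins or ends. The two requests lie in one cluster of $v$. So they pass through the same phase of level $i+1$, unless $v$ had a takeover between the two moments.

It follows that $v$ leads to at most $L$ phases of level $i+1$ on the routes to $V$. If $i\le j-h$ it leads to only one, since by (C4) a takeover would cause a jump of at least $T_j$. This proves (a).

The same argument shows that a single epoch owns at most $L^h$ phases with slot $I$. A large epoch that owns such a phase begins with a jump of at least $T_j$, so it is already in progress when the first phase with slot $I$ is born. Now (b) follows from Lemma \ref{few}.
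\end{proof}

We now come to the main count. A phase is expensive only if its requests need many phantoms outside one small ball. Around each such phantom, the number of phantoms doubles when we go up $h$ scales, and this can happen at only a few scales. Different phases have different natural timetables, so we judge each phase by the timetables that are calm just after its slot. One such timetable then judges a slot of every level at once.

For $w\ge0$, consider the last moment at which a request entered a phase while the calendar was at most $w$. Let $Y_w$ be a calm $n$-timetable for the record of the head at that moment, or the empty timetable if there is no such moment. By (C1), we have the following.

$(*)$ \emph{If a request entered a phase at calendar time $u\le w$, then $Y_w$ serves it at most $w-u$ before its end. In particular, the request is within $w-u$ of the position of its phantom.}

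For a phantom $y$ of $Y_w$, let $N(y,\rho)$ be the number of phantoms whose positions are within $\rho$ of that of $y$. Call $y$ \emph{exposed at level $j$} if $N(y,T_{j-h})\ge2N(y,T_j)$. Considering each residue class of levels modulo $h$, we see that a phantom is exposed at no more than $h(L-1)$ levels. Also:

$(**)$ \emph{If the distance between two phantoms is more than $2T_j$ and at most $T_{j-h}/2$, then one of them is exposed at level $j$.}

Indeed, their balls of radius $T_j$ are disjoint, and we may take the one whose ball contains fewer phantoms.

For a slot $I$ of level $j>j_0$, let $I^+$ be the next slot of level $j$, and let $x(I)$ be the least number of phantoms of $Y_w$ exposed at level $j$, over all $w\in I^+$. For a slot of the top level let $x(I)=n$. Summing over all slots of level at least $j_0$ that meet $[0,U]$, and integrating over $w\in[0,U+2T]$, we get
\begin{equation}\label{packing}
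\sum_I|I|\,x(I)\le n(U+T)+h(L-1)n(U+2T)\le2hLn(U+T).
\end{equation}

For each slot $I$, fix some $w\in I^+$ attaining the minimum, and \emph{mark} the exposed phantoms of $Y_w$. At the top level, take any $w\in I^+$ and mark every phantom. For a phase $v$ with slot $I$, let $x(v)$ be the number of marked phantoms that serve a request in its record. By $(*)$, any two requests of phases with slot $I$ that have the same phantom are within $2|I|$. So by Lemma \ref{mult}(a), each marked phantom counts towards at most $L^h$ such phases. Therefore
\begin{equation}\label{S}
S:=4L\sum_vT_v\,x(v)\le En(U+T).
\end{equation}

\begin{lemma}\label{light}
Let $v$ be a phase of level $j$.
\begin{enumerate}
\item[(a)] Any set of requests in its record that are pairwise more than $6T_j$ apart has at most $x(v)+1$ members.
\item[(b)] Summing over all the sub-teams that $v$ ever has, $\sum_P\ell_P\le4Lx(v)$.
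\end{enumerate}
\end{lemma}

\begin{proof}
We use the timetable $Y_w$ fixed for the slot of $v$. By $(*)$, it has length at most $2T_j$ on the record of $v$. We claim that any two requests of $v$ with unmarked phantoms are within $6T_j$. This clearly gives (a).

At the top level there is nothing to prove. Otherwise, when $v$ receives its last request, its record lies in one cluster of a phase of level $j-1$. By $(*)$, each request of that cluster is within $2T_{j-1}$ of its phantom. So the phantoms of the cluster are connected by steps of length at most $2D_{j-1}$, and any two are within $2kD_{j-1}\le T_{j-h}/2$. By $(**)$, the unmarked ones are pairwise within $2T_j$. Each request of $v$ is within $2T_j$ of its phantom, and the claim follows.

For (b), let $y(K)$ be the number of phantoms used by a cluster $K$. This is at least its demand, and clusters that exist at the same time use disjoint sets of phantoms. By the claim, at most one of them uses an unmarked phantom; call it \emph{special}. The values $y(K)$ of the others add up to at most $x(v)$. If the special cluster is not the leader, its demand is at most twice the leader's. So at any time the clusters other than the leader have total demand at most $2x(v)$. We apply this just before each request that causes a takeover, and once more at the end of $v$. It shows that the teams which do not die in mergers contribute at most $2Lx(v)$.

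Now consider a merger. One of the merging clusters is spared, namely the leader or the chosen one, and the others each have at most twice its demand. Let $K^*$ be the special cluster if it takes part, and otherwise a merging cluster with $y(K^*)$ largest. The teams that die contribute at most $2\sum y(K)$, summed over the merging clusters $K\ne K^*$. Each phantom counted here is marked. After the merger, either its cluster is special, and it is never counted again, or its cluster uses at least twice as many phantoms as before. So it is counted at most $L$ times, and mergers contribute at most $2Lx(v)$.
\end{proof}

Thus $\sum_PT_P\ell_P\le S$, where the sum is over all sub-teams of phases of the league. The argument looks circular, since $S$ is bounded in terms of the calendar and the teams themselves push the calendar on. We chose $M$ and $b$ so that they push it only slightly.

\begin{lemma}\label{budget}
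We have $U+T\le2(t+T)$, and so $S\le2EW$. The children of the league have total budget at most $70EW$.
\end{lemma}

\begin{proof}
Let $R_i$ be the sum of $\int q\,ds$ over the epochs of the league of depth $i$, where the head has depth $0$. Let $R_i'$ be the same sum over the heads of children of the league that have depth $i$. Then $R_0\le nt$. By \eqref{quotas}, Lemma \ref{lead}(d) and Lemma \ref{basic},
\[
R_{i+1}+R_{i+1}'\le R_i+8\sum T_P\ell_P,
\]
where the sum is over the sub-teams of phases of the league that have depth $i+1$. Hence each $R_i$ is at most $nt+8S$, and so is $\sum_iR_i'$.

We now bound the four contributions to $U$. Rule (C1) contributes $t$. A large epoch has quota more than $n/(4B)$ and depth less than $64B$, so (C2) contributes at most
\[
\frac1M\cdot\frac{4B}n\cdot64B\,(nt+8S).
\]
A team $P$ with a large epoch has $\ell_P>n/(32B)$, and it causes at most $12M$ jumps of size $T_P/b$. So (C3) contributes at most $384MBS/(bn)$. A phase $v$ with a takeover has had two clusters, so $x(v)\ge1$ by Lemma \ref{light}(a). Hence (C4) contributes at most $S/b^h\le S/(b^3n)$. Using \eqref{S} and $t\le U$, we obtain
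\[
U\le t+O(E/B)\,(U+T).
\]
Since $E=B^{o(1)}$, this gives the first statement.

A child whose head starts with quota $q_0$ has size $2q_0$, which is at most four times the quota throughout the epoch. If its team is $P$, then its size is at most $16\ell_P$ and its top slots have length $T_P/b$. So the children have total budget at most
\[
4\sum_iR_i'+\sum_P6M\cdot16\ell_P\cdot\frac{T_P}b\le4nt+33S\le70EW.\qedhere
\]
\end{proof}

Note that $B$ does not appear in the factor $70E$, although the size drops by a factor of $B$ from a league to its children. Powers of $B$ will appear in the cost of each league, but they are not multiplied from one generation to the next.

\section{The cost of the strategy}

We share the charges of Lemma \ref{price} among the leagues. A league pays for the posts of its phases, for the quotas and posts of the sub-teams of its phases, and for the moves of bases made during its epochs. The transfers are easy to count from Lemma \ref{light}. The bases need more care, because a base moves whenever a new phase starts, even at scales where nothing else is happening. We shall charge each move at the scale of the distance it covers.

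\begin{lemma}\label{cost}
A league with budget $W$ pays at most $B^{21}W$.
\end{lemma}

\begin{proof}
We keep the notation of Section 3, and start with the transfers. By Lemma \ref{basic}, the quota of a sub-team $P$ accounts for $O(M\ell_P)$ of them.

Posts are removed no more often than they are created. A new anchor is not a post, since its request has just been handed down. An old anchor can become a post only in a round in which a sub-phase of its object is born or dies, or in which a sub-team with a request near it dies. (If the base moves and the sub-phase survives, the old base is still in the record of the sub-phase.)

A team $P$ of level $j$ has at most $\ell_P$ anchors. It has at most $b+6M$ sub-phases during its large epochs. In a small epoch in which its clock advances by $t'$, it has at most $2t'/T_{j+1}+2$, by Lemma \ref{budget} applied to the child league. So it has $O(Mb)$ sub-phases in all, and creates $O(Mb\,\ell_P)$ posts.

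Suppose a phase $v$ ever has a post. The post is not near the base, so Lemma \ref{light}(a) shows that $x(v)\ge1$, and hence that $v$ has at most $2x(v)$ anchors. It has at most $b+L$ sub-phases. Also, the record of a sub-team $P$ comes near at most $\ell_P$ of its anchors, as requests near different anchors are more than $2T_v$ apart.

By Lemma \ref{light}(b), a phase $v$ and its sub-teams therefore account for $O(MbL\,x(v))$ transfers. Each is charged $90MbT_v$. So the transfers cost $O(M^2b^2S)$ in total.

Now consider a move of a base from $c$ to $r\ne c$, at calendar time $u_1$. Put $\delta=d(c,r)$, and let $i$ be the smallest level among the new phases. If $i\ge j_0+3$, then $c$ and $r$ lie in one cluster of a live phase $v$ of level $i-2$. We use the first of the following cases that applies.

\emph{Case 1: $i\le j_0+2$.} The charge is at most $9nD_{j_0-1}=90Mb\,|I|\,x(I)$, where $I$ is the current top slot. We assign the move to $I$.

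\emph{Case 2: $\delta\ge2D_{i-2}$.} Write $D=D_{i-2}$. For each integer $a$ with $0\le2aD\le\delta$, the cluster contains a request whose distance from $c$ lies in $(2aD-D,2aD]$. These requests are pairwise more than $D$ apart, so $x(v)\ge\lfloor\delta/(2D)\rfloor\ge\delta/(4D)$. Hence $\delta\le40M|I|\,x(I)$, where $I$ is the slot of $v$. We assign the move to $I$.

\emph{Case 3: the move is the first of its epoch.} Then the epoch is large and its team $P$ has level $i-1$, so $\delta\le20MbT_P$. A team has at most $6M$ epochs, so these moves cost $O(M^2bS)$ in total.

In the remaining cases, let $u_0$ be the calendar time of the previous move of this base, which was in the same epoch. Here a move from $c$ to $c$ counts as a move, so in any case $c$ entered a phase at time $u_0$. Choose $j$ with $10T_j\le\delta<10T_{j-1}$. Since $\delta<2D_{i-2}$, we have $j\ge i-2>j_0$.

\emph{Case 4: $u_1-u_0\ge T_j$.} Then $\delta\le10b(u_1-u_0)$. The intervals $(u_0,u_1)$ for one epoch are disjoint, so by Lemma \ref{few} these moves cost $O(bB^2U)$ in total.

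\emph{Case 5: $u_1-u_0<T_j$.} Let $I$ be the slot of level $j$ containing $u_1$, and let $w\in I^+$. By $(*)$, the requests $c$ and $r$ are within $3T_j$ and $2T_j$ of their phantoms in $Y_w$. So the distance between these phantoms is between $5T_j$ and $11T_{j-1}$, and by $(**)$ one of them is exposed at level $j$. As $w$ was arbitrary, $x(I)\ge1$, and so $\delta\le10b\,|I|\,x(I)$. We assign the move to $I$.

A move assigned to a slot $I$ of level $j$ is charged at most $90Mb\,|I|\,x(I)$. It has $i\le j+2$, so it creates a phase of level $j+2$ whose slot lies in $I$. By Lemma \ref{mult}(b), at most $2^{12}b^2B^2L^h$ moves are assigned to $I$. By \eqref{packing}, the moves in Cases 1, 2 and 5 cost $O(Mb^3B^2En(U+T))$ in total.

By Lemma \ref{budget}, each of our totals is $O(B^{20}EW)$, and the result follows as $E=B^{o(1)}$.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $k\ge3$ and every metric space, the time-optimal $k$-server problem has a deterministic online algorithm with competitive ratio at most
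\[
k\cdot\exp\big(C(\ln k)^{2/3}(\ln\ln k)^{1/3}\big).
\]
\end{theorem}

\begin{proof}
For bounded $k$ this follows from the ratio $2k^2-k$ of \cite{KP,KT}, so let $k$ be large.

Suppose first that $\Delta$ is known, and let $t$ be the least length of a $k$-timetable for the whole sequence. The league of the root has budget at most $k(t+\Delta)$. Sizes drop by a factor of at least $B$ from a league to its children, so there are at most $\log_Bk$ further generations. By Lemmas \ref{budget} and \ref{cost}, the total cost, including the first round, is at most $Fk(t+\Delta)$, where
\[
F=3B^{21}(70E)^{\log_Bk}.
\]
By our choice of $B$, we have $\ln F=O((\ln k)^{2/3}(\ln\ln k)^{1/3})$.

In general, let $\Delta$ be the least number of the form $2^a$, with $a\in\mathbb Z$, that is at least the diameter of $X_0$ together with the requests so far. (While this diameter is $0$ we need not move.) Whenever $\Delta$ changes we start the strategy afresh, with the current request as its first. The servers only ever stand on requests or on points of $X_0$, so $\Delta$ is a valid bound for each run.

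The runs deal with disjoint blocks of consecutive requests, so their values of $t$ add up to at most $\OPT$. Every request is within $\OPT$ of $X_0$, so their values of $\Delta$ add up to at most $4(\diam X_0+2\,\OPT)$. Hence the total cost is at most $9Fk\cdot\OPT+4Fk\diam X_0$.
\end{proof}

Frei, Komm, Stocker and Whittington \cite{FKSW} proved that every deterministic algorithm has ratio at least $k+1$ in any Euclidean space, including the line, and at least $k$ on any connected unweighted graph with more than $k$ vertices. So we have the following.

\begin{corollary}
The best deterministic competitive ratio for the time-optimal $k$-server problem is $k^{1+o(1)}$. This holds for the worst metric space, and also for each Euclidean space and each connected unweighted graph with more than $k$ vertices.
\end{corollary}

\section{Open Questions}

We have not tried to optimise the factor $k^{o(1)}$. Most of $E$ comes from the $L^h$ in Lemma \ref{mult}, which arises because a takeover throws away everything below the old leader. Even if $E$ were a constant, however, balancing $E^{\log_Bk}$ against a power of $B$ would leave a factor $\exp(O(\sqrt{\ln k}))$. So a linear bound seems to need a different way of sharing out the servers.

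\begin{question}
Is there a deterministic $O(k)$-competitive algorithm for the time-optimal $k$-server problem in every metric space? Is there one on the line?
\end{question}

Each round of our strategy is a finite computation, but it involves finding shortest timetables, and the offline problem in the time model is NP-hard \cite{Lom}.

\begin{question}
Can the ratio $k^{1+o(1)}$ be achieved by a deterministic algorithm that runs in polynomial time?
\end{question}

Lastly, one may ask whether the fast holes are really necessary. A slide is cheap only because we do not pay for the total distance travelled. The following would strengthen Theorem \ref{main}, and would also contain the classical upper bound up to a factor of $k^{o(1)}$.

\begin{question}
Is there a deterministic online algorithm whose total distance travelled is, up to an additive constant, at most $k^{1+o(1)}$ times the optimal cost in the time model?
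\end{question}

\begin{thebibliography}{99}

\bibitem{BBMN} N. Bansal, N. Buchbinder, A. M\k{a}dry and J. Naor, \emph{A polylogarithmic-competitive algorithm for the $k$-server problem}, J. ACM \textbf{62} (2015).

\bibitem{BEJK} N. Bansal, M. Eli\'a\v{s}, \L. Je\.z and G. Koumoutsos, \emph{The $(h,k)$-server problem on bounded depth trees}, ACM Trans. Algorithms \textbf{15} (2019).

\bibitem{BCLLM} S. Bubeck, M. B. Cohen, J. R. Lee, Y. T. Lee and A. M\k{a}dry, \emph{$k$-server via multiscale entropic regularization}, Proc. STOC 2018.

\bibitem{CKZ} C. Coester, E. Koutsoupias and M. Zbysi\'nski, \emph{The $k$-server conjecture is true}, arXiv:2609.15979 (2026).

\bibitem{CMP} A. Cot\'e, A. Meyerson and L. Poplawski, \emph{Randomized $k$-server on hierarchical binary trees}, Proc. STOC 2008.

\bibitem{FRT} J. Fakcharoenphol, S. Rao and K. Talwar, \emph{A tight bound on approximating arbitrary metrics by tree metrics}, J. Comput. System Sci. \textbf{69} (2004), 485--497.

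\bibitem{FRR} A. Fiat, Y. Rabani and Y. Ravid, \emph{Competitive $k$-server algorithms}, J. Comput. System Sci. \textbf{48} (1994), 410--428.

\bibitem{FKSW} F. Frei, D. Komm, M. Stocker and P. Whittington, \emph{Time-optimal $k$-server}, Proc. ISAAC 2025, LIPIcs \textbf{359}, 32:1--32:17; full version arXiv:2503.05589.

\bibitem{Gil} B. Gillott, \emph{A covering pursuit game}, arXiv preprint (2025).

\bibitem{KP} E. Koutsoupias and C. H. Papadimitriou, \emph{On the $k$-server conjecture}, J. ACM \textbf{42} (1995), 971--983.

\bibitem{KT} E. Koutsoupias and D. S. Taylor, \emph{The CNN problem and other $k$-server variants}, Theoret. Comput. Sci. \textbf{324} (2004), 347--359.

\bibitem{Lee} J. R. Lee, \emph{Fusible HSTs and the randomized $k$-server conjecture}, Proc. FOCS 2018.

\bibitem{Lom} O. Lomachenko, \emph{Hardness of the offline time-optimal $k$-server problem}, Discrete Appl. Math., doi:10.1016/j.dam.2026.10.026.

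\bibitem{MMS} M. S. Manasse, L. A. McGeoch and D. D. Sleator, \emph{Competitive algorithms for server problems}, J. Algorithms \textbf{11} (1990), 208--230.

\bibitem{OAI} OpenAI, \emph{Squared-logarithmic randomized $k$-server on arbitrary metrics}, preprint (2026), \url{github.com/openai/math}.

\bibitem{Sch} H. Schwede, \emph{Logarithmic bounds for the time-optimal $k$-server problem on the line with cumulative requests}, arXiv:2611.40928 (2026).

\end{thebibliography}
\end{document}
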